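\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Assumption}[Lemma]{Assumption}
\newtheorem{Example}[Lemma]{Example}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\calL}{\mathcal L}
\newcommand{\calC}{\mathcal C}
\newcommand{\calE}{\mathcal E}
\newcommand{\bD}{\mathbf D}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title{Complex Boundary Harnack Estimates.\\
Analyticity of the dimension of harmonic measure.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The dimension of harmonic measure on a planar self-similar Cantor set is
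known to vary continuously with the set. We show that it varies
real-analytically, and so does the whole $L^q$-spectrum. This holds in every
$\RR^d$ and for self-conformal boundaries which need not be disconnected,
such as quasi-Fuchsian limit sets. The main step is a boundary Harnack
principle for small complex perturbations of a real elliptic operator, valid
in any bounded uniform domain with the capacity density condition.
Positivity, which is lost for such operators, is replaced by the invariance
of a family of complex cones.
\end{abstract}

\section{Introduction}

The dimension of the harmonic measure $\omega$ of a domain in $\RR^d$ is the
least Hausdorff dimension of a set of full measure. It equals one for simply
connected planar domains \cite{Mak85} and is at most one for all planar
domains \cite{JW88}. In $\RR^3$ it may lie on either side of two
\cite{Wol95}. For self-similar Cantor sets in the plane, Carleson
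\cite{Car85} and Makarov and Volberg \cite{MV86} brought $\omega$ within the
thermodynamic formalism; for self-similar sets in $\RR^d$ see \cite{CS26}.
The potential is a limit of quotients of Green functions and is not known
explicitly.

Ruelle \cite{Rue82} proved that the Hausdorff dimension of a conformal
repeller is a real-analytic function of parameters. We consider the
corresponding problem for $\dim\omega$. For polynomial Julia sets there is an
explicit formula \cite{Man84,Prz85}, because $\omega$ is then the measure of
maximal entropy. For general planar Cantor sets the known result is
continuity, due to Batakis \cite{Bat00,Bat06} and to Batakis and Havard
\cite{BH24}, who also allow non-autonomous constructions. We know of no
earlier proof of differentiability, even for the four-corner set as a
function of its contraction ratio. We prove real-analyticity in every
dimension $d\ge2$, without assuming that the boundary is disconnected.

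A complex value of the parameter leads to an elliptic operator with complex
coefficients. For such operators there is a theory of regularity and of
boundary value problems (see e.g.\ \cite{Aus96,Bar13,DP19}), but in general
no positive solution and no Harnack inequality. We must nevertheless divide
one solution by another, arbitrarily close to a fractal boundary. We show
that the Green potential stays in a narrow complex cone at every boundary
point and every scale. The cones give a lower bound for its modulus, and
their contraction gives H\"older continuity of quotients.

The scheme of extending a Martin kernel holomorphically and then perturbing
a transfer operator was used by Ledrappier \cite{Led12} and Gou\"ezel
\cite{Gou17} for random walks on free and hyperbolic groups. Analyticity
through cone contraction goes back to Ruelle \cite{Rue79}, and complex cones
were developed by Rugh \cite{Rugh10}. Lower bounds are obtained from
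functionals which do not vanish on such a cone by Dubois and Rugh
\cite{DR10}. Our cones are simple enough to be treated directly. From
potential theory we need Hardy's inequality and the real boundary Harnack
principle.

\section{Assumptions and results}

Let $\Omega\subset\RR^d$, $d\ge 2$, be a bounded domain. We write
$\delta(x)=\dist(x,\partial\Omega)$ and $U(\xi,r)=\Omega\cap B(\xi,r)$.

\begin{Definition}\mbox{}
\begin{enumerate}
\item[A1.] $\Omega$ is \emph{uniform} if the following two conditions hold.
There is $c>0$ so that each $U(\xi,r)$ with $\xi\in\partial\Omega$,
$r<\diam\Omega$, contains a \emph{corkscrew point}, i.e.\ a point where
$\delta\ge cr$. For each $k$ there is $M_k$ so that any $x,y\in\Omega$ with
$|x-y|\le k\min(\delta(x),\delta(y))$ are joined by a path in $\Omega$ of
length at most $M_k\delta(x)$ on which $\delta\ge\delta(x)/M_k$.
\item[A2.] $\Omega$ satisfies the \emph{capacity density condition} if, for
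the same $\xi$ and $r$, the capacity of $\overline B(\xi,r)\setminus\Omega$
relative to $B(\xi,2r)$ is at least $c\,r^{d-2}$.
\end{enumerate}
\end{Definition}

\begin{Assumption}
Throughout, $\Omega$ satisfies A1 and A2, and $A_0$ is a real, symmetric,
bounded, measurable and uniformly elliptic matrix field. We fix a non-zero
function $\psi\ge0$ in $C_c^\infty(\Omega)$.
\end{Assumption}

Put $\bD u=(\nabla u,u/\delta)$ and $\calE=L^\infty(\Omega;M_{d+1}(\CC))$.
To $E\in\calE$ we associate the operator $L_E$ given by the bilinear form
\begin{equation}
 \langle L_Eu,\varphi\rangle=\int A_0\nabla u\cdot\nabla\varphi
   +\int E\,\bD u\cdot\bD\varphi .
\end{equation}
This allows a complex principal part, first order terms of size
$\|E\|/\delta$ and a potential of size $\|E\|/\delta^2$. For
$\xi\in\partial\Omega$ let $W(\xi,r)$ be the space of
$u\in H^1_{\rm loc}(U(\xi,r))$ for which
\[
 \|u\|_{\xi,r}=\Big(r^{2-d}\int_{U(\xi,r)}|\bD u|^2\Big)^{1/2}<\infty .
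\]
Finiteness of this norm expresses that $u$ vanishes on
$\partial\Omega\cap B(\xi,r)$. By Hardy's inequality (recalled in Section
\ref{sec prelim}) and a Neumann series, for small $\|E\|$ the equation
$L_Eg=\psi$ has a unique solution $g_E\in H^1_0(\Omega)$, which depends
holomorphically on $E$. The function $g_0$ is positive.

\begin{Example}
In the model case of a half-space, the operator $-\Delta+\kappa\delta^{-2}$
has the solution $\delta^s$ with $s=\frac12(1+\sqrt{1+4\kappa})$. When
$\kappa$ is not real, however small, this solution winds infinitely often
around the origin as $\delta\to0$. So one cannot expect $g_E/g_0$ to be
close to one, or even to stay in a half-plane.
\end{Example}

\begin{Theorem}\label{thm bhp}
There are constants $\varepsilon,r_0,\alpha,C>0$ so that the following holds
for $\|E\|<\varepsilon$.
\begin{enumerate}
\item[(1)] The function $g_E$ is continuous and has no zero in $\Omega$.
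More precisely $g_E=g_0\exp(w_E)$, where $w_E(x)$ is holomorphic in $E$ and
\[
 |w_E(x)|\le C\|E\|\Big(1+\log\frac{\diam\Omega}{\delta(x)}\Big).
\]
\item[(2)] Let $\xi\in\partial\Omega$ and $r\le r_0$. Let $u\in W(\xi,r)$
solve $L_Eu=0$ and put $N=\|u\|_{\xi,r}/\|g_E\|_{\xi,r}$. Then for
$x,y\in U(\xi,r/8)$,
\[
 \Big|\frac{u}{g_E}(x)\Big|\le CN,\qquad
 \Big|\frac{u}{g_E}(x)-\frac{u}{g_E}(y)\Big|
   \le CN\Big(\frac{|x-y|}{r}\Big)^{\alpha}.
\]
\end{enumerate}
\end{Theorem}

\section{Self-conformal boundaries and analyticity}

In our applications $A_0$ is the identity. Let $K\ne\emptyset$ be an open
and closed subset of $\partial\Omega$. Let $\omega$ be the restriction to $K$
of harmonic measure. Its \emph{$L^q$-spectrum} is
\begin{equation}
 \tau(q)=\liminf_{r\to0}\frac{\log S_q(r)}{\log r},\qquad
 S_q(r)=\int_K\omega(B(x,r))^{q-1}\,d\omega(x),\quad q\in\RR .
\end{equation}
It does not depend on the pole.

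Consider finitely many open sets $N_a\Subset N_a'$ and conformal
diffeomorphisms $f_a$ of $N_a'$ onto open subsets of $\RR^d$. For a word
$w=a_1\cdots a_n$ we put $f_w=f_{a_n}\circ\dots\circ f_{a_1}$. The word is
\emph{admissible} at $\xi\in K$ if the points $\xi_0=\xi$,
$\xi_k=f_{a_k}(\xi_{k-1})$ satisfy $\xi_{k-1}\in N_{a_k}$ for all $k$.

\begin{Definition}
The maps $f_a$ make $(\Omega,K)$ \emph{self-conformal} if:
\begin{enumerate}
\item[B1.] $f_a^{-1}(\Omega)=\Omega\cap N_a'$ and $f_a^{-1}(K)=K\cap N_a'$.
\item[B2.] The sets $N_a$ cover $K$, and $\inf|Df_a|>1$ for every $a$.
\item[B3.] For each $y\in K$, the points of $K$ that are sent to $y$ by a
non-empty admissible word are dense in $K$.
\end{enumerate}
\end{Definition}

The sets $N_a$ may overlap, and no Markov property is required.

\begin{Definition}
An \emph{analytic deformation} consists of bounded domains $\Omega_t$
satisfying A2, homeomorphisms $h_t:\overline\Omega\to\overline\Omega_t$ and
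conformal diffeomorphisms $f_{a,t}$ defined on $N_a'$. Here $t$ lies near $0$
in $\RR^p$, $h_0={\rm id}$ and $f_{a,0}=f_a$. With $K_t=h_t(K)$ we require:
\begin{enumerate}
\item[D1.] $f_{a,t}(x)$ is real-analytic in $(t,x)$ and satisfies B1 for
$(\Omega_t,K_t)$.
\item[D2.] $h_t(x)$ is continuous in $(t,x)$, and
$h_t\circ f_a=f_{a,t}\circ h_t$ wherever both sides are defined.
\item[D3.] $h_t:\Omega\to\Omega_t$ is a $C^2$ diffeomorphism, equal to the
identity on a fixed neighbourhood of $\partial\Omega\setminus K$. For each
open $F\Subset\Omega$ the map $t\mapsto h_t\in C^2(\overline F)$ is
real-analytic near $0$.
\end{enumerate}
\end{Definition}

In D3 the radius of convergence may depend on $F$.

\begin{Theorem}\label{thm analytic}
Consider an analytic deformation of a self-conformal pair $(\Omega,K)$. Let
$\omega_t$ be the harmonic measure of $\Omega_t$ on $K_t$, with spectrum
$\tau_t$. There is a neighbourhood $T$ of $0$ such that
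$(t,q)\mapsto\tau_t(q)$ is real-analytic on $T\times\RR$. For $t\in T$ and
$\omega_t$-almost every $x$,
\[
 \lim_{r\to0}\frac{\log\omega_t(B(x,r))}{\log r}=\tau_t'(1).
\]
In particular $\dim\omega_t=\tau_t'(1)$ is real-analytic on $T$.
\end{Theorem}

\section{Examples}

In the two situations below the maps $h_t$ can be constructed, so that only
the dynamics enters the hypotheses.

\begin{Theorem}\label{thm cantor}
Let $T\subset\RR^p$ be open and let $X\subset\RR^d$ be a bounded domain. For
$t\in T$ let $S_{1,t},\dots,S_{m,t}$, $m\ge2$, be injective conformal
contractions of $X$ onto relatively compact subsets of $X$, real-analytic in
$(t,x)$. Let $K_t$ be the attractor. Suppose that the sets $S_{a,t}(K_t)$ are
disjoint and that $\dim_HK_t>d-2$. Then the dimension of the harmonic measure
of $\RR^d\setminus K_t$ is real-analytic on $T$, and its spectrum is
real-analytic on $T\times\RR$.
\end{Theorem}

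The condition on $\dim_HK_t$ serves to make $K_t$ non-polar. It is automatic
in the plane.

\begin{Example}
Let $C_a\subset[0,1]$ be the symmetric Cantor set of ratio $a$. The dimension
of harmonic measure on the four-corner set $C_a\times C_a$ is real-analytic
for $0<a<1/2$. The same holds for $C_a\times\{0\}\subset\RR^2$. For
$C_a^3\subset\RR^3$ it holds on $1/8<a<1/2$.
\end{Example}

\begin{Theorem}\label{thm klein}
Let $\Gamma$ be a convex cocompact group of M\"obius transformations of
$\RR^d\cup\{\infty\}$. Suppose that its domain of discontinuity has a bounded
invariant component $\Omega$. Let $\rho_t$ be a real-analytic family of
representations of $\Gamma$ in the M\"obius group, with $\rho_0$ the
inclusion. For small $t$ the group $\rho_t(\Gamma)$ has an invariant component
$\Omega_t$ close to $\Omega$, and the conclusions of Theorem
\ref{thm analytic} hold for its harmonic measure.
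\end{Theorem}

\begin{Example}
Bending a closed hyperbolic $3$-manifold along an embedded totally geodesic
surface \cite{JM87} deforms the unit sphere of $\RR^3$ into a family of
quasi-spheres. The dimension of their interior harmonic measure is
real-analytic for small bending angles.
\end{Example}

\section{Preliminaries}\label{sec prelim}

Constants $C$ may change from line to line. They never depend on the boundary
point, on the radius or on $E$. We write $\asymp$ for two-sided bounds. We
use three known facts about the real operator $L_0$.

\begin{enumerate}
\item[F1.] (Hardy's inequality \cite{Anc86,Lew88}.) Under A2 we have
$\int|\bD\varphi|^2\le C\int|\nabla\varphi|^2$ on $H^1_0(\Omega)$.
Conversely, a function with $\bD\varphi\in L^2(\Omega)$ lies in
$H^1_0(\Omega)$.
\item[F2.] If $u\in W(\xi,r)$ and $L_0u=0$, then $u$ vanishes continuously on
$\partial\Omega\cap B(\xi,r)$ and
\[
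 \sup_{U(\xi,3r/4)}|u|\le C\|u\|_{\xi,r},\qquad
 \|u\|_{\xi,r/2}\le C\sup_{U(\xi,r)}|u| .
\]
These are Wiener's criterion, Moser's bound for subsolutions, and
Caccioppoli's inequality combined with F1.
\item[F3.] (Boundary Harnack principle and Carleson estimate; see
\cite{Aik01} for the Laplacian and \cite{LS14,AHMT23} in general.) There is
$M>1$ with the following property for small $r$. If $u,v$ are positive
solutions in $U(\xi,Mr)$ that vanish continuously on
$\partial\Omega\cap B(\xi,Mr)$, then $\sup(u/v)\le C\inf(u/v)$ on $U(\xi,r)$.
Moreover $\sup_{U(\xi,r)}u\le Cu(z)$ for any corkscrew point $z$ of
$U(\xi,r)$.
\end{enumerate}

Fix $r_0$ so small that F3 applies to $g_0$ for all radii up to $2r_0$. From
F2, F3 and Harnack's inequality along the paths in A1 we get, for $r\le r_0$,
\begin{equation}\label{g0}
 \|g_0\|_{\xi,r}\asymp\sup_{U(\xi,2r)}g_0\asymp g_0(x)
 \qquad\text{if } x\in U(\xi,r),\ \delta(x)\ge\kappa r .
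\end{equation}
Only the last comparison depends on $\kappa$. In particular
$\|g_0\|_{\xi,\theta r}\asymp\|g_0\|_{\xi,r}$, with constants depending on
$\theta\in(0,1)$. When $\xi$ is fixed we use the normalized norm
\[
 |u|_r=\|u\|_{\xi,r}/\|g_0\|_{\xi,r}.
\]

\begin{Lemma}\label{lem real}
There are $\alpha_0,\theta_0>0$ so that the following holds. If $r\le r_0$,
$u\in W(\xi,r)$ and $L_0u=0$, then $u/g_0$ has a limit $\ell(u)$ at $\xi$,
and
\[
 |\ell(u)|\le C|u|_r,\qquad
 |u-\ell(u)g_0|_{\theta r}\le C\theta^{\alpha_0}|u|_r
 \quad(0<\theta\le\theta_0).
\]
\end{Lemma}

\begin{proof}
We may take $u$ real with $|u|_r=1$. On $U(\xi,r/2)$ write $u=u_+-u_-$, where
$u_\pm$ solve the Dirichlet problem with data $\max(\pm u,0)$. By F2 we have
$0\le u_\pm\le C\|g_0\|_{\xi,r}$. Apply F3 to $u_\pm+g_0$ and $g_0$, and
evaluate the quotient at a corkscrew point using \eqref{g0}. This gives
$|u|\le Cg_0$ on $U(\xi,r/2M)$.

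For $s\le r/2M$ let $m_-$ and $m_+$ be the infimum and supremum of $u/g_0$ on
$U(\xi,s)$. Apply F3 to $u-m_-g_0$ and $m_+g_0-u$, each increased by an
arbitrarily small multiple of $g_0$. It follows that the oscillation of
$u/g_0$ drops by a fixed factor when $s$ is divided by $M$. So the limit
exists, and $|u-\ell(u)g_0|\le C\theta^{\alpha_0}g_0$ on $U(\xi,2\theta r)$.
We conclude by F2 and \eqref{g0}.
\end{proof}

The next lemma is the stability of interior H\"older regularity under complex
perturbations, due to Auscher \cite{Aus96}. We include the short proof.

\begin{Lemma}\label{lem interior}
There is $\gamma>0$ so that the following holds for small $\|E\|$. Let
$x\in\Omega$, $\delta=\delta(x)$, and let $L_Eu=\phi$ in $B=B(x,\delta/2)$,
with $\phi$ bounded. Then on $B(x,\delta/4)$,
\[
 \sup|u|+\delta^\gamma[u]_{C^\gamma}\le
 C\Big(\delta^{2-d}\int_B|\bD u|^2\Big)^{1/2}+C\delta^2\|\phi\|_\infty .
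\]
\end{Lemma}

\begin{proof}
Rescale $B$ to the unit ball. For $|y|\le1/2$ and $s\le1/2$ put
$\Phi(s)=\int_{B(y,s)}(|\nabla u|^2+|u|^2)$. Let $v$ solve $L_0v=0$ in
$B(y,s)$ with $u-v\in H^1_0$. The energy estimate gives
$\|u-v\|_{H^1}^2\le C\|E\|^2\Phi(s)+Cs^{d+2}\|\phi\|^2_\infty$. De Giorgi's
estimates apply to the real and imaginary parts of $v$. Hence, for some
$\gamma\in(0,1/2)$ and all $s'<s$,
\[
 \Phi(s')\le C\big((s'/s)^{d-2+4\gamma}+\|E\|^2\big)\Phi(s)
   +Cs^{d+2}\|\phi\|_\infty^2 .
\]
For small $\|E\|$, iteration with a fixed small ratio $s'/s$ yields
$\Phi(s)\le Cs^{d-2+2\gamma}(\Phi(1/2)+\|\phi\|_\infty^2)$. Morrey's lemma
gives the claim.
\end{proof}

\section{The complex cones. Proof of Theorem \ref{thm bhp}}

Fix $\xi\in\partial\Omega$ and let $r\le r_0$. For $u\in W(\xi,r)$ let $Pu$
be the solution of $L_0Pu=0$ with $u-Pu\in H^1_0(U(\xi,r))$. By F1 the
projection $P$ is bounded, uniformly in $\xi$ and $r$. We define a linear
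functional and a seminorm on $W(\xi,r)$ by
\[
 a_r(u)=\ell(Pu),\qquad b_r(u)=|u-a_r(u)g_0|_r .
\]
Neither depends on $E$. We have $a_r(g_0)=1$, $|a_r(u)|\le C_1|u|_r$ and
$|u|_r\le|a_r(u)|+b_r(u)$.

\begin{Lemma}\label{lem step}
There is $\theta\in(0,1)$ with the following property. For each
$e\in(0,1/8]$ there is $\varepsilon>0$ so that, if $\|E\|<\varepsilon$,
$u\in W(\xi,r)$ and $L_Eu=0$, then
\begin{equation}\label{step}
 |a_{\theta r}(u)-a_r(u)|+b_{\theta r}(u)\le\tfrac14\,b_r(u)+e\,|a_r(u)| .
\end{equation}
\end{Lemma}

\begin{proof}
Put $z=u-Pu$. Testing both equations against $\bar z$ gives
$\int A_0\nabla z\cdot\nabla\bar z=-\int E\,\bD u\cdot\bD\bar z$. By F1 we get
$|z|_r\le C\|E\|\,|u|_r$, and therefore
$|z|_{\theta r}\le C(\theta)\|E\|\,|u|_r$.

Let $v=u-a_r(u)g_0$. Then $v=Pv+z$ and $\ell(Pv)=0$, so Lemma \ref{lem real}
gives
\[
 |v|_{\theta r}\le C\theta^{\alpha_0}b_r(u)
   +C(\theta)\|E\|\,\big(|a_r(u)|+b_r(u)\big).
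\]
Since $a_{\theta r}(u)-a_r(u)=a_{\theta r}(v)$, the left side of \eqref{step}
is at most $(1+2C_1)|v|_{\theta r}$. Choose $\theta\le\theta_0$ with
$(1+2C_1)C\theta^{\alpha_0}\le1/8$, and then $\varepsilon$ with
$(1+2C_1)C(\theta)\varepsilon\le e$.
\end{proof}

The number $\theta$ is now fixed, and $e$ will be chosen below. Consider the
complex cones
\[
 \calC_r=\{u\in W(\xi,r):\ b_r(u)\le4e\,|a_r(u)|\}.
\]
On $\calC_r$ we have $\frac12|a_r(u)|\le|u|_r\le\frac32|a_r(u)|$. If
$u\in\calC_r$ is a non-zero solution, the right side of \eqref{step} is at
most $2e|a_r(u)|$. Consequently
\begin{equation}\label{invariance}
 \Big|\frac{a_{\theta r}(u)}{a_r(u)}-1\Big|\le\frac14
 \qquad\text{and}\qquad u\in\calC_{\theta r}.
\end{equation}

For $\theta r_0<r\le r_0$ the norms $\|g_0\|_{\xi,r}$ are bounded below, so
$|g_E-g_0|_r\le C\|E\|$. After decreasing $\varepsilon$ we have
$g_E\in\calC_r$ and $|a_r(g_E)-1|\le1/4$ for these $r$. By induction
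$g_E\in\calC_r$ for \emph{all} $\xi$ and all $r\le r_0$. It follows from
\eqref{invariance} that
\begin{equation}\label{doubling}
 \|g_E\|_{\xi,s}\asymp\|g_E\|_{\xi,r}\qquad(\theta r\le s\le r\le r_0).
\end{equation}

\begin{proof}[Proof of part (1)]
Let $\delta(x)\le r_0/2$. Choose a nearest boundary point $\xi$ and put
$r=2\delta(x)$ and $B'=B(x,\delta(x)/4)$. Consider
\[
 v=\big(g_E/a_r(g_E)-g_0\big)\big/\|g_0\|_{\xi,r}
\]
on $B'$, rescaled to the unit ball. Its $L^2$-norm is at most $Ce$ because
$g_E\in\calC_r$. Its $C^\gamma$-norm is at most $C$, by Lemma
\ref{lem interior} applied to $g_E$ and to $g_0$. By interpolation
$\sup|v|\le Ce^{2\gamma/(d+2\gamma)}$. In view of \eqref{g0} we can now fix
$e$ so small that
\begin{equation}\label{pointwise}
 \Big|\frac{g_E}{a_r(g_E)\,g_0}-1\Big|\le\frac12,
 \quad\text{hence}\quad |g_E|\asymp\|g_E\|_{\xi,r},\qquad\text{on } B'.
\end{equation}
On the compact set $\{\delta\ge r_0/2\}$ the same interpolation gives
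$|g_E/g_0-1|\le1/2$ for small $\varepsilon$.

The value $g_E(x)$ is holomorphic in $E$, being a uniform limit of averages
over small balls. By \eqref{invariance} and \eqref{pointwise}, the quotient
$g_E(x)/g_0(x)$ is a product of at most $C(1+\log(\diam\Omega/\delta(x)))$
factors. Each is holomorphic in $E$, lies within $1/2$ of $1$, and equals $1$
at $E=0$. Let $w_E(x)$ be the sum of their principal logarithms. The Schwarz
lemma supplies the factor $\|E\|$ in the bound.
\end{proof}

We turn to the projective contraction.

\begin{Lemma}\label{lem contraction}
Let $\beta=\log3/\log(1/\theta)$. For $u$ and $N$ as in Theorem
\ref{thm bhp}(2) there is $c\in\CC$ with $|c|\le CN$ and
\[
 \|u-c\,g_E\|_{\xi,s}\le CN(s/r)^\beta\,\|g_E\|_{\xi,s}\qquad(0<s\le r).
\]
\end{Lemma}

\begin{proof}
We let the index $j$ stand for the radius $\theta^jr$ and put
\[
 c_j=\frac{a_j(u)}{a_j(g_E)},\qquad v_j=u-c_jg_E,\qquad
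 m_j=\frac{|v_j|_j}{|a_j(g_E)|}.
\]
Then $|c_0|+m_0\le CN$. The function $v_j$ is a solution with $a_j(v_j)=0$.
So \eqref{step} reads
\[
 |a_{j+1}(v_j)|+b_{j+1}(v_j)\le\tfrac14|v_j|_j .
\]
Now $c_{j+1}-c_j=a_{j+1}(v_j)/a_{j+1}(g_E)$ and $g_E\in\calC_{j+1}$, whence
\[
 |v_{j+1}|_{j+1}=b_{j+1}(v_{j+1})
 \le b_{j+1}(v_j)+4e\,|a_{j+1}(v_j)|\le\tfrac14|v_j|_j .
\]
As $|a_{j+1}(g_E)|\ge\frac34|a_j(g_E)|$, we obtain $m_{j+1}\le m_j/3$ and
$|c_{j+1}-c_j|\le m_j/3$. With $c=\lim c_j$ this proves the claim for
$s=\theta^jr$. The other radii follow from \eqref{doubling}.
\end{proof}

\begin{proof}[Proof of part (2)]
For $\zeta\in\partial\Omega\cap B(\xi,r/4)$ we have
$U(\xi,r/4)\subset U(\zeta,r/2)\subset U(\xi,r)$. By \eqref{doubling} and
Lemma \ref{lem contraction} there is $c(\zeta)$ with $|c(\zeta)|\le CN$ and
\begin{equation}\label{campanato}
 \|u-c(\zeta)g_E\|_{\zeta,s}\le CN(s/r)^\beta\|g_E\|_{\zeta,s}
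 \qquad(s\le r/2).
\end{equation}
Let $\zeta,\zeta'$ be two such points at distance $s\le r/8$. Then
$U(\zeta,s)\subset U(\zeta',2s)\subset U(\zeta,3s)$. Subtracting the two
approximations on $U(\zeta,s)$ and using \eqref{doubling} we find
\begin{equation}\label{c holder}
 |c(\zeta)-c(\zeta')|\le CN(s/r)^\beta .
\end{equation}
For $s>r/8$ this follows from the bound on $c$.

Let $x\in U(\xi,r/8)$ and let $\zeta_x$ be a nearest boundary point. Use
\eqref{campanato} with $s=2\delta(x)$, Lemma \ref{lem interior} and the lower
bound in \eqref{pointwise}. On $B(x,\delta(x)/4)$ we get
\begin{equation}\label{whitney}
 \sup|u/g_E-c(\zeta_x)|+\delta(x)^\gamma[u/g_E]_{C^\gamma}
 \le CN(\delta(x)/r)^\beta .
\end{equation}
This bounds $|u/g_E|$. Put $\alpha=\min(\beta,\gamma)$. If
$|x-y|<\max(\delta(x),\delta(y))/4$, the H\"older estimate follows from
\eqref{whitney}. Otherwise $\delta(x),\delta(y)\le4|x-y|$ and
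$|\zeta_x-\zeta_y|\le9|x-y|$. It then follows from \eqref{whitney} and
\eqref{c holder}.
\end{proof}

\section{Extending the Jacobians to complex parameters}

We now consider an analytic deformation, with $A_0$ the identity. The
parameter neighbourhood will be shrunk finitely many times. Fix open sets
$N_a\Subset N_a''\Subset N_a'$ and put $K^a=K\cap\overline{N_a''}$.

\begin{Lemma}\label{lem distortion}
For small $\eta>0$ the following holds.
\begin{enumerate}
\item[(1)] Let $w$ be admissible at $\xi$ and put $\lambda=|Df_w(\xi)|$. The
inverse $\phi_w$ of $f_w$ is defined on $B=B(f_w\xi,\eta)$, and the
intermediate images lie in the sets $N''_{a_k}$. Moreover
$|\nabla\log|D\phi_w||\le C$ and
\[
 B(\xi,\eta/C\lambda)\subset\phi_w(B)\subset B(\xi,C\eta/\lambda).
\]
\item[(2)] There is an open set $F\Subset\Omega$ with the following property.
For each $x\in\Omega$ close to $K$, some such $f_w$ is defined on
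$B(x,\delta(x))$ and maps $B(x,\delta(x)/2)$ into $F$. On $B(x,\delta(x))$ we
have $|Df_w|\asymp1/\delta(x)$ and $|\nabla\log|Df_w||\le C/\delta(x)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For small $\eta$ each $f_{a_k}^{-1}$ is a uniform contraction of
$B(\xi_k,\eta)$ into $B(\xi_{k-1},\eta)\subset N''_{a_k}$. The chain rule and
a geometric series give (1). For (2), let $\xi$ be a boundary point nearest to
$x$. Take an infinite admissible word at $\xi$ and its longest prefix $w$ with
$2\delta(x)\le\eta/C\lambda$. Then $\lambda\asymp1/\delta(x)$. By B1, $f_w$
maps $B(x,\delta(x))$ injectively into $\Omega$, with derivative
$\asymp\lambda$. So the image of the half ball stays at a definite distance
from $\partial\Omega$.
\end{proof}

For a $C^2$ diffeomorphism $h$ we put
\[
 h^*u=|\det Dh|^{\frac{d-2}{2d}}\,u\circ h,\qquad
 Q_h(h^*u,h^*\varphi)=\int\nabla u\cdot\nabla\varphi ,
\]
where $u\in H^1_{\rm loc}$ and $\varphi\in H^1$ has compact support. A change
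of variables gives
\begin{equation}\label{Qh}
 Q_h(v,\varphi)=\int A(\nabla v-v\,\mathbf b)\cdot(\nabla\varphi-\varphi\,\mathbf b),
\end{equation}
with $A=|\det Dh|^{2/d}(Dh^{T}Dh)^{-1}$ and
$\mathbf b=\frac{d-2}{2d}\nabla\log|\det Dh|$. For conformal $f$ the map $f^*$
is the Kelvin transform, and $Q_f=Q_{\rm id}$. Consequently
$Q_{f\circ h}=Q_h$.

\begin{Proposition}\label{prop coefficients}
There is a holomorphic map $t\mapsto E_t\in\calE$, defined near $0$ in
$\CC^p$, such that $E_0=0$ and
$\langle L_{E_t}v,\varphi\rangle=Q_{h_t}(v,\varphi)$ for real $t$.
\end{Proposition}

\begin{proof}
Enlarge $F$ so that it contains every ball $B_x=B(x,\delta(x)/2)$ which is
not treated by Lemma \ref{lem distortion}(2) and is not contained in the
fixed neighbourhood of D3. By D3 and \eqref{Qh}, on $F$ the form
$Q_{h_t}-Q_{\rm id}$ equals $\int E'_t\,\bD v\cdot\bD\varphi$. Here
$E'_t\in L^\infty(F)$ extends holomorphically and $E'_0=0$.

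Let $x$ be close to $K$ and let $f=f_w$ be given by Lemma
\ref{lem distortion}(2). On $B_x$ we have $h_t\circ f=f_{w,t}\circ h_t$, so
$Q_{h_t\circ f}=Q_{h_t}$ there. For $\varphi$ supported in $B_x$ this means
\[
 (Q_{h_t}-Q_{\rm id})(v,\varphi)
 =(Q_{h_t}-Q_{\rm id})\big((f^{-1})^*v,\ (f^{-1})^*\varphi\big).
\]
The point is that $f$ does not depend on $t$. By the distortion bounds,
$\bD((f^{-1})^*v)\circ f=|Df|^{-d/2}M_x\bD v$, where the matrix field $M_x$ is
bounded independently of $x$. So on $B_x$ our form has the coefficient
$M_x^T(E'_t\circ f)M_x$. This is holomorphic and bounded on a complex
neighbourhood of $0$, uniformly in $x$. On the remaining balls we use the
coefficient $E_t'$ or $0$.

Take a partition of unity $(\vartheta_i)$ subordinate to a cover of $\Omega$ by
balls $B_x$ with bounded overlap, such that $|\nabla\vartheta_i|\le C/\delta$.
Then $\bD(\vartheta_i\varphi)$ is a bounded matrix times $\bD\varphi$. Writing
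$\varphi=\sum\vartheta_i\varphi$ and summing the local coefficients gives
$E_t$.
\end{proof}

Put $g_t=g_{E_t}$ and let $t$ be real and small. By F1,
$Q_{h_t}(v,\bar v)\asymp\int|\nabla v|^2$ for compactly supported $v$. So
$h_t^*$ is an isomorphism of $H^1_0(\Omega_t)$ onto $H^1_0(\Omega)$. Thus
$g_t=h_t^*G_t$, where $G_t$ is the Green potential in $\Omega_t$ of a non-zero
continuous function $\psi_t\ge0$ with compact support.

Extended by zero, $G_t$ is continuous, by A2. Near $K_t$ its Laplacian is the
average of harmonic measure over poles with density $\psi_t$. By Harnack's
inequality this is comparable to harmonic measure, so we may take
$\omega_t=\Delta G_t|_{K_t}$. By A2 it has full support in $K_t$. Let
$\mu_t(Y)=\omega_t(h_tY)$ be the corresponding measure on $K$, and set
\[
 \lambda_{a,t}=|Df_{a,t}|\circ h_t,\qquad
 J_{a,t}=\frac{d(\mu_t\circ f_a)}{d\mu_t}\qquad\text{on } K^a .
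\]

\begin{Proposition}\label{prop jacobians}
The derivative $J_{a,t}$ exists and is positive. For some $\alpha\in(0,1)$ the
maps $t\mapsto\log\lambda_{a,t}$ and $t\mapsto\log J_{a,t}$ extend
holomorphically near $0$ in $\CC^p$, with values in $C^\alpha(K^a)$.
\end{Proposition}

\begin{proof}
By Cauchy's formula, a bounded map into $C^\alpha$ is holomorphic as soon as
its value at each point is. We use this twice.

\emph{The expansion rate.} Let $\xi\in K$ and choose an infinite admissible
word, with orbit $(\xi_n)$. There are uniform constants $\eta'>0$ and
$\kappa<1$ with the following property. For small complex $t$, the map
$\phi_{n,t}=f_{a_n,t}^{-1}$ extends holomorphically to a $\kappa$-contraction
of the ball of radius $\eta'$ around $\xi_n$ in $\CC^d$, with values in the
corresponding ball around $\xi_{n-1}$. Hence
\[
 H_t(\xi)=\lim_n\phi_{1,t}\circ\dots\circ\phi_{n,t}(\xi_n)
\]
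is holomorphic in $t$, and $|H_t(\xi)-\xi|\le C|t|<\eta'/2$. For real $t$ it
equals $h_t(\xi)$, by D2. So it does not depend on the word.

Let $\Lambda>1$ bound the derivatives of the $f_a$ on $N_a''$. If $\xi'\in K$
and $|\xi-\xi'|<\eta'\Lambda^{-n}/2$, the images $\xi_k'$ of $\xi'$ under the
same maps stay within $\eta'/2$ of $\xi_k$ for $k\le n$. The identity
$H_t(\xi')=\phi_{1,t}\circ\dots\circ\phi_{n,t}(H_t(\xi_n'))$ holds for real
$t$, hence for complex $t$. Thus $|H_t(\xi)-H_t(\xi')|\le2\eta'\kappa^n$, and
$H_t$ is uniformly H\"older. It remains to compose $H_t$ with the holomorphic
extension of $\log|Df_{a,t}|$.

\emph{The Jacobian.} Let $\xi\in K^a$ and fix a small $r$. The function
$u_t=f_a^*g_t$ depends holomorphically on $t$ in $W(\xi,r)$. For real $t$ it
equals $h_t^*f_{a,t}^*G_t$, and $f_{a,t}^*G_t$ is harmonic in
$h_t(U(\xi,r))$. So $L_{E_t}u_t=0$ for real $t$. By the identity theorem the
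same is true for complex $t$.

By Theorem \ref{thm bhp} the quotient $u_t/g_t$ is defined and uniformly
H\"older on $U(\xi,r/8)$. Its interior values are holomorphic in $t$, and so
are its boundary values $R_{a,t}$, being uniform limits. Covering $K^a$ by
finitely many balls, we see that $t\mapsto R_{a,t}\in C^\alpha(K^a)$ is
holomorphic. By F3 we have $R_{a,0}>0$, so $\log R_{a,t}$ is holomorphic for
small $t$. It is therefore enough to show, for real $t$, that
\begin{equation}\label{jacobian}
 J_{a,t}=\lambda_{a,t}^{(d-2)/2}\,R_{a,t}.
\end{equation}

Put $u=f_{a,t}^*G_t$. By conformal covariance of the Laplacian,
\[
 \Delta u=|Df_{a,t}|^{(2-d)/2}\ \omega_t\circ f_{a,t}.
\]
Suppose that $c\,G_t\le u\le c'G_t$ on a small ball centred on $K_t$. The
functions $u-c\,G_t$ and $c'G_t-u$ are continuous and non-negative there,
harmonic in $\Omega_t$ and zero elsewhere. They are thus subharmonic, and
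$c\,\omega_t\le\Delta u\le c'\omega_t$ on that ball. Since $u/G_t$ extends
continuously to the boundary, with values $R_{a,t}\circ h_t^{-1}$, we obtain
$\Delta u=(R_{a,t}\circ h_t^{-1})\,\omega_t$. This is \eqref{jacobian}.
\end{proof}

\section{Proof of Theorem \ref{thm analytic}}\label{sec transfer}

Let $\chi_a=\dist(\cdot,N_a^c)/\sum_b\dist(\cdot,N_b^c)$. This is a Lipschitz
partition of unity on $K$. On $C^\alpha(K)$ we define
\begin{equation}
 \calL_{t,q,s}\,v=\sum_a\big(\chi_a\,J_{a,t}^{-q}\,\lambda_{a,t}^{s}\,v\big)
   \circ f_a^{-1},
\end{equation}
where each term is extended by zero outside $f_a(K\cap N_a)$. By Proposition
\ref{prop jacobians} this operator is holomorphic in $(t,q,s)$.

For real parameters, Proposition \ref{prop rpf} in the appendix shows that the
spectral radius $\varrho(t,q,s)$ is a simple isolated eigenvalue with a
strictly positive eigenfunction. This eigenvalue continues analytically. At
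nearby real parameters the continued eigenfunction is still positive, so the
continued eigenvalue is the spectral radius. Hence $\varrho$ is real-analytic.
By positivity, $\partial_s\log\varrho\ge\min\log\lambda_{a,t}>0$. The equation
$\varrho(t,q,s)=1$ therefore has a unique solution $s(t,q)$, which is
real-analytic. We claim that $s(t,q)=\tau_t(q)$.

Fix real $t,q,s$. Constants may now depend on them. For a word $w$ admissible
at $\xi$, let $\chi_w(\xi)$, $J_w(\xi)$ and $\lambda_w(\xi)$ be the products of
the $\chi_a$, $J_{a,t}$ and $\lambda_{a,t}$ along the orbit. For other words
put $\chi_w(\xi)=0$.

Apply Lemma \ref{lem distortion}(1) to the maps $f_{a,t}$ at $h_t(\xi)$, with
$\eta$ small. The preimage under $f_{w,t}$ of the ball $B(h_tf_w\xi,\eta)$ lies
between two balls around $h_t(\xi)$ of radii $\asymp1/\lambda_w(\xi)$. If
$\xi'\in K$ and $h_t(\xi')$ lies in this preimage, the orbits of $\xi'$ and
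$\xi$ stay close up to time $n=|w|$, because $h_t^{-1}$ is uniformly
continuous. Their distance at time $k$ is then exponentially small in $n-k$.
Since $\log J_{a,t}$ is H\"older, the Jacobian of $f_w$ at $\xi'$ is
$\asymp J_w(\xi)$. The measures of the $\eta$-balls are bounded below, so the
preimage has measure $\asymp1/J_w(\xi)$.

Adding a letter to $w$ changes $J_w$ by a bounded factor. It multiplies
$\lambda_w$ by a factor in a compact subset of $(1,\infty)$. It follows that
\[
 \omega_t\big(B(h_t\xi,r)\big)\asymp1/J_w(\xi)
 \qquad\text{whenever } r\asymp1/\lambda_w(\xi).
\]
In particular $\omega_t$ is doubling. Moreover, if $w_n$ are the prefixes of
any infinite admissible word at $\xi$, then
\[
 \sum_{n\ge0}J_{w_n}(\xi)^{1-q}\lambda_{w_n}(\xi)^s\asymp
 \sum_{k\ge0}\omega_t\big(B(h_t\xi,2^{-k})\big)^{q-1}\,2^{ks}.
\]
The numbers $\chi_w(\xi)$ define a probability measure on such words. We
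average over it and integrate in $\xi$. Since
$\int\calL_{t,q,s}^n1\,d\mu_t=\sum_{|w|=n}\int\chi_wJ_w^{1-q}\lambda_w^s\,d\mu_t$,
the result is
\[
 \sum_{n\ge0}\int\calL_{t,q,s}^n1\,d\mu_t\ \asymp\
 \sum_{k\ge0}S_q(2^{-k})\,2^{ks}.
\]
The terms on the left are $\asymp\varrho^n$, so that series converges exactly
when $s<s(t,q)$. The abscissa of convergence on the right is $\tau_t(q)$. This
proves the claim.

The passage to local dimensions is standard \cite{Nga97}. We have
$\tau_t(1)=0$. Let $D=\tau_t'(1)$ and $\epsilon>0$. For $q>1$ close to $1$ and
small $r$, Chebyshev's inequality gives
\[
 \omega_t\{x:\ \omega_t(B(x,r))\ge r^{D-\epsilon}\}
 \le S_q(r)\,r^{-(q-1)(D-\epsilon)}\le r^{(q-1)\epsilon/2}.
\]
With $q<1$ we bound the set where $\omega_t(B(x,r))\le r^{D+\epsilon}$ in the
same way. The Borel--Cantelli lemma along $r=2^{-k}$ shows that the local
dimension is $D$ almost everywhere.\qed

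\section{Constructing deformations. Proofs of Theorems \ref{thm cantor}
and \ref{thm klein}}

\begin{proof}[Proof of Theorem \ref{thm cantor}]
It suffices to work near one parameter, say $t=0$. Let $B$ be a large ball and
$\Omega_t=B\setminus K_t$. By the maximum principle, the Green functions of
$\Omega_t$ and of $\RR^d\setminus K_t$ are comparable near $K_t$. The argument
following \eqref{jacobian} then shows that the two harmonic measures are
comparable on $K_t$.

By bounded distortion, each small ball $B(\xi,r)$ with $\xi\in K_t$ contains a
uniformly bi-Lipschitz copy of $rK_t$. Since $K_t$ is non-polar, A2 holds. By
separation and bounded distortion there is $c>0$ so that no two distinct points
$x,y\in K_0$ are joined by a chain in $K_0$ with steps at most $c|x-y|$. Every
local Hausdorff limit of dilates of $K_0$ is therefore totally disconnected.
Its complement in $\RR^d$ is dense and connected. A failure of A1 at small
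scales near $K_0$ would contradict this after rescaling (cf.\ \cite{Vai88}).
At large scales and near $\partial B$, condition A1 is clear.

Write $S_a=S_{a,0}$. Let $V$ be a thin metric neighbourhood of $K_0$, so that
the sets $S_a(\overline V)$ are disjoint and contained in $V$. Put
$N_a'=S_a(V)$ and $f_{a,t}=S_{a,t}^{-1}$, and let $N_a\Subset N_a'$ be a
neighbourhood of $S_a(K_0)$. Then B1--B3 and D1 hold for small $t$.

Choose smooth cut-off functions $\vartheta_a$ equal to $1$ near
$S_a(\overline V)$, with disjoint compact supports in $V\cap S_a(X)$. For small
$t$ the map
\[
 k_t={\rm id}+\sum_a\vartheta_a\,(S_{a,t}\circ S_a^{-1}-{\rm id})
\]
is a diffeomorphism of $\RR^d$ with compact support in $V$. Put
$h_t^{(0)}={\rm id}$. Let $h_t^{(n+1)}$ equal
$S_{a,t}\circ h_t^{(n)}\circ S_a^{-1}$ on $S_a(V)$, and $k_t$ elsewhere. By
induction these are diffeomorphisms with compact support in $V$.

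Outside the $n$-th generation images of $V$, the maps $h_t^{(j)}$ with $j\ge n$
coincide. They send each such image onto the corresponding one for the
parameter $t$. So they converge uniformly to a homeomorphism $h_t$, which
conjugates the two systems on $V$. On a compact set disjoint from $K_0$ it
equals some $h_t^{(n)}$. There it is locally a finite composition of the
$S_{a,t}$, of $k_t$ and of the $S_a^{-1}$, and so is analytic in $t$ with values
in $C^2$. Thus D2 and D3 hold, and Theorem \ref{thm analytic} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm klein}]
The set $K=\partial\Omega$ is the limit set. The group acts minimally on $K$
and cocompactly on $\Omega$. Every point of $K$ is expanded by some element of
$\Gamma$ \cite{Sul85}. So we can choose $f_a\in\Gamma$ satisfying B1 and B2, and
Lemma \ref{lem distortion} applies.

\emph{Condition B3.} Take $\eta$ smaller than a Lebesgue number of the cover
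$(N_a)$. Then any open set meeting $K$ contains an open subset that is mapped
onto an $\eta$-ball centred on $K$ by a word admissible at all of its points
in $K$. The expansion may be taken as large as we wish. By minimality and
compactness there is a finite set $\Gamma_0\subset\Gamma$ such that the
$\Gamma_0$-translates of any such ball cover $K$.

Cover $K$ by finitely many balls $U_i$ of radius $\eta/4$ centred on $K$. By
composition we find, for each $i$, finitely many elements of $\Gamma$ that are
expanding on open subsets of $U_i$ whose images cover $K$. We add these to the
family. Every $\eta$-ball centred on $K$ contains some $U_i$, so B3 holds.

\emph{Conditions A1 and A2.} The orbits of a point of $\Omega$ and of $\infty$
both accumulate on all of $K$. So each $\eta$-ball centred on $K$ contains balls
of a fixed radius in $\Omega$ and outside $\overline\Omega$. Pulling these back
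by Lemma \ref{lem distortion}(1) gives corkscrew points and A2.

For $x,y$ as in A1, the same lemma gives $\gamma\in\Gamma$ with
$|D\gamma(x)|\asymp1/\delta(x)$ which sends both points into a compact subset
of $\Omega$ depending only on $k$. Join the images by a path of bounded length
in a larger compact set. The pole of $\gamma^{-1}$ lies outside $\Omega$, so
$\gamma^{-1}$ has bounded distortion near this path. Its image is the path
required in A1.

\emph{The deformation.} Identify $\RR^d\cup\{\infty\}$ with the future null rays
of $\RR^{d+1,1}$. Let $\iota(x)$ be a smooth choice of a vector on the ray $x$,
and let $\mathbf e$ be a future timelike vector. Choose $\vartheta\ge0$ in
$C_c^\infty(\Omega)$ with $\sum_\gamma\vartheta\circ\gamma>0$ on $\Omega$, and
put
\[
 X_t(x)=\sum_{\gamma\in\Gamma}\vartheta(\gamma x)\,\rho_t(\gamma)^{-1}\iota(\gamma x),
 \qquad
 Y_t(x)=\sum_{\gamma\in\Gamma}\vartheta(\gamma x)\,\rho_t(\gamma)^{-1}\mathbf e .
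\]
Both maps are $\rho_t$-equivariant. The vector $X_0(x)$ lies on the ray $x$, and
$Y_0(x)$ is timelike. For small $t$ there is thus a unique small $s$ for which
$X_t+sY_t$ is null. It is a simple root of a quadratic equation with
$\Gamma$-invariant coefficients, so by cocompactness the range of $t$ is uniform
in $x$. Let $h_t(x)$ be the resulting ray. Then $h_t$ is equivariant and
analytic in $t$ on compact subsets of $\Omega$, and $h_0={\rm id}$.

Put $f_{a,t}=\rho_t(f_a)$. We finish by the usual argument for structural
stability \cite{Sul85}. For $x$ near $K$ take the word of Lemma
\ref{lem distortion}(2), with orbit $x=x_0,\dots,x_n\in F$. The inverse branches
contract by some $\kappa<1$, so
\[
 |h_tx_{k-1}-x_{k-1}|\le\kappa\,|h_tx_k-x_k|+C|t| .
\]
Hence $|h_t-{\rm id}|\le C|t|$ on $\Omega$. If two points of $\Omega$ lie in the
same set $\phi_w(B)$ with $|w|=n$, their images under $h_t$ are within
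$C\kappa^n$ of each other. So $h_t$ extends equivariantly to
$\overline\Omega$, continuously in $(t,x)$.

Suppose that $h_t(x)=h_t(y)$. Then $|\gamma x-\gamma y|\le C|t|$ for all
$\gamma\in\Gamma$. If $x,y\in K$, expansion forces $x=y$. If $x\in\Omega$, we move
$x$ into a fixed compact set, near which $h_t$ is injective, and again $x=y$. So
$h_t$ is a homeomorphism onto the closure of an invariant domain $\Omega_t$,
whose boundary $h_t(K)$ is the limit set of $\rho_t(\Gamma)$. The exterior balls
of fixed radius persist after a slight shrinking, so $\Omega_t$ satisfies A2 as
before. Thus D1--D3 hold, and Theorem \ref{thm analytic} applies.
\end{proof}

\appendix
\section{Transfer operators with vanishing weights}

Operators of the following kind were studied by Ruelle \cite{Rue90}. We keep
the notation of Section \ref{sec transfer}.

\begin{Proposition}\label{prop rpf}
Let $p_a\in C^\alpha(K^a)$ be strictly positive and let
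$\calL v=\sum_a(\chi_ap_av)\circ f_a^{-1}$. The spectral radius of $\calL$ on
$C^\alpha(K)$ is $\varrho=\lim\|\calL^n1\|_\infty^{1/n}>0$. It is an isolated,
algebraically simple eigenvalue with a strictly positive eigenfunction.
\end{Proposition}

\begin{proof}
Condition B3 has the following consequence:
\begin{equation}\label{irreducible}
 \text{if } 0\le v\in C(K),\ v\ne0 \text{ and } y\in K,
 \text{ then } \calL^nv(y)>0 \text{ for some } n\ge1 .
\end{equation}
In particular $\calL1>0$, so $\varrho>0$. We have
$\calL^nv=\sum_{|w|=n}p_w\cdot v\circ\phi_w$ with $0\le p_w\in C^\alpha(K)$. If
$p_w(y)\ne0$, then $\phi_w$ contracts $B(y,\eta)$ by $\kappa^n$, for a fixed
$\kappa<1$. Therefore
\[
 [\calL^nv]_{C^\alpha}\le\kappa^{n\alpha}\|\calL^n1\|_\infty[v]_{C^\alpha}
   +C_n\|v\|_\infty .
\]
Since $C^\alpha(K)$ embeds compactly in $C(K)$, Hennion's theorem \cite{Hen93}
bounds the essential spectral radius by $\kappa^\alpha\varrho$. The spectral
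radius is at least $\varrho$, and all eigenvalues have modulus at most $\varrho$.
So it equals $\varrho$, and there is an eigenfunction $v$ whose eigenvalue has
this modulus.

Then $\calL|v|\ge\varrho|v|$, so $(z-\calL)^{-1}|v|\ge|v|/(z-\varrho)$ for
$z>\varrho$. Thus $\varrho$ is a pole of the resolvent. The leading Laurent
coefficient is a non-zero positive operator. Applied to $1$ it gives an
eigenfunction $v_0\ge0$, and $v_0>0$ by \eqref{irreducible}. Hence
$\varrho^{-n}\calL^n$ is bounded in the supremum norm, which excludes a Jordan
block. If $v_1$ is a real eigenfunction for $\varrho$, then $v_1-cv_0$ is
non-negative and has a zero when $c=\min(v_1/v_0)$. By \eqref{irreducible} it
vanishes identically.
\end{proof}

\end{document}
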